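\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\1}{\mathbf{1}}

\title{Fluctuations of the optimal matching on the flat torus:\\
super-roughness in dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the optimal quadratic matching between the square grid and a
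uniform sample on the two-dimensional torus is super-rough. Let $h_L$ be the
stream function of its displacement field on the torus of side $L$. As
$r=|z-z'|\to\infty$, uniformly in $L$,
\begin{align*}
\E\bigl(h_L(z)-h_L(z')\bigr)^2\sim\frac{\log^2r}{8\pi^2},
\qquad
\frac{h_L(z)-h_L(z')}{\log r}\Longrightarrow N\Bigl(0,\frac1{8\pi^2}\Bigr).
\end{align*}
This is the squared-logarithm law that Toner and DiVincenzo predicted for glassy
planar surfaces. For this model, and for the matching of two independent samples,
we also show that $h_L/\sqrt{\log L}$ converges to a Gaussian free field with an
explicit constant. The Monge--Amp\`ere approximation does not see these
fluctuations, since it makes $h_L$ vanish.

The proof rests on an exact identity, valid in every dimension and for every
sample size. When the displacements are tested against a divergence-free field,
every product over distinct sample points has mean zero. We combine this identity
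with the log-concavity of the displacement vector to control all scales at once.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The random matching problem asks for the cheapest pairing of two point clouds.
Since the work of Ajtai, Koml\'os and Tusn\'ady \cite{AKT84}, most results have
concerned its cost. For squared distances, Caracciolo, Lucibello, Parisi and
Sicuro \cite{CLPS14} proposed to treat the displacement as the Coulomb field of
the points. Ambrosio, Stra and Trevisan \cite{AST19} confirmed the resulting
formula for the mean cost in the plane. The fluctuations of the cost of
transporting the uniform measure to a sample were recently determined by Feng and
Mordant \cite{FM26} in dimensions two to four, and by Feng \cite{Fen26} in
dimensions five and higher.

Less is known about the fluctuations of the matching itself. In the semi-discrete
problem, where one side is the uniform measure, the Coulomb approximation of the
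optimal map was justified in \cite{AGT19,GHO21}. Goldman and Huesmann \cite{GH}
deduced that the displacement converges to a curl-free Gaussian field. In that
problem the displacement is exactly a gradient, by Brenier's theorem. The
correlation functions predicted in \cite{CS15} for matchings of points to points
are also those of a gradient.

A matching of points to points, however, can circulate. Think of its edges as a
flow. The divergence of this flow is the difference of the two point measures,
whichever matching is chosen. What the optimization selects is the
divergence-free part, and the results above do not describe it. In the plane this
part is encoded by a height function.

For heights of disordered planar systems there is a well-known prediction.
Building on the renormalization analysis of Cardy and Ostlund \cite{CO82}, Toner
and DiVincenzo \cite{TD90} argued that in the glassy phase the variance of a
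height difference grows like $\log^2r$, rather than like $\log r$. This is called
\emph{super-roughness}. It has been seen numerically in ground states of surfaces
on a disordered substrate \cite{ZMS96,RB97} and in dimer models with random
weights \cite{PRLSW12}. We know of no published proof for these models.
Conformally invariant behavior has also been conjectured for the Euclidean
assignment problem \cite{CSS26}.

Here we prove the squared-logarithm law, with its exact constant and a Gaussian
limit, for the optimal matching of a grid to a uniform sample. We also find the
macroscopic limit of the divergence-free part for this model and for two
independent samples.

\subsection{Model and results}

Let $L$ be a positive integer, $n=L^2$ and $\T_L=(\R/L\Z)^2$. For $y\in\T_L$,
write $[y]\in\R^2$ for a shortest representative and $|y|$ for its length. Let
$Y_1,\ldots,Y_n$ be independent uniform points of $\T_L$. We match them to $n$
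\emph{sites}, chosen in one of two ways.
\begin{itemize}
\item In the \emph{grid model}, the sites are the points of $\Lambda=(\Z/L\Z)^2$.
\item In the \emph{two-sample model}, the sites are $n$ further independent
uniform points $X_1,\ldots,X_n$.
\end{itemize}
The bijection minimizing the sum of squared distances is almost surely unique.
If it joins the site $x$ to $Y_j$, we write
\begin{align*}
Y(x):=Y_j,\qquad D_x=D^j:=[Y_j-x].
\end{align*}
Thus lower indices label the displacements by sites, and upper indices label them
by sample points.

Let $G$ be the mean-zero solution of $-\Delta G=\delta_0-1/n$ on $\T_L$, and let
$K=-\nabla G$. Near the origin, $K$ is a smooth perturbation of
$\kappa(y):=y/(2\pi|y|^2)$. With $(y_1,y_2)^\perp=(-y_2,y_1)$, define the
\emph{height function}
\begin{align}\label{eq:height}
h_L(z):=\sum_xK(x-z)^\perp\cdot D_x .
\end{align}
It solves $-\Delta h_L=\operatorname{curl}\sum_xD_x\delta_x$, so it is the stream
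function in the Helmholtz decomposition of the displacement. To first order, each
summand is the angle under which an edge is seen from $z$, divided by $2\pi$.
Summing such angles is the usual way to give a height to a dimer configuration.
The analogue of \eqref{eq:height} for the semi-discrete problem is identically
zero.

\begin{theorem}\label{thm:main}
Consider the grid model and points $z,z'\in\Lambda+(\frac12,\frac12)$. Along every
sequence of triples $(L,z,z')$ such that $r:=|z-z'|\to\infty$,
\begin{align*}
\frac{h_L(z)-h_L(z')}{\log r}\Longrightarrow N\Bigl(0,\frac1{8\pi^2}\Bigr),
\end{align*}
and all moments converge. In particular, uniformly in $L$,
\begin{align*}
\E\bigl(h_L(z)-h_L(z')\bigr)^2=\Bigl(\frac1{8\pi^2}+o(1)\Bigr)\log^2r .
\end{align*}
\end{theorem}

The theorem covers both $r\asymp L$ and the limit in which $L\to\infty$ first. In
the usual normalization $\E(2\pi h(z)-2\pi h(z'))^2\sim A\log^2r$, it gives
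$A=1/2$. For comparison, \cite{PRLSW12} quotes the numerical value $0.39$ for a
lattice ground state. We prove nothing here about the lattice models of
\cite{ZMS96,RB97,PRLSW12}.

\begin{theorem}\label{thm:gff}
Put $\alpha=1$ in the grid model and $\alpha=2$ in the two-sample model. For every
smooth divergence-free vector field $v_0$ on the unit torus, as $L\to\infty$,
\begin{align*}
\frac1{L\sqrt{\log L}}\sum_xv_0(x/L)\cdot D_x
\Longrightarrow N\Bigl(0,\frac\alpha{4\pi}\int|v_0|^2\Bigr).
\end{align*}
Consequently, when tested against smooth functions, $h_L(L\,\cdot)/\sqrt{\log L}$
converges in law to $\sqrt{\alpha/4\pi}$ times the mean-zero Gaussian free field
with covariance $(-\Delta)^{-1}$.
\end{theorem}

Constant fields are allowed, so this includes a central limit theorem for the net
displacement $\sum_xD_x$. There is no conflict with the Coulomb approximation,
whose gradient part contributes at the larger order $L^2$ for a general test
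field.

Both theorems come from the following identity.

\begin{theorem}\label{thm:identity}
Let $d,n\ge1$. Match $n$ distinct deterministic sites of a flat torus
$(\R/L\Z)^d$ optimally to independent uniform points $Y_1,\ldots,Y_n$. If $f$ is a
bounded function and $v$ is a bounded divergence-free vector field, then
\begin{align}\label{eq:identity}
\E\prod_{j=1}^n\bigl(f(Y_j)+v(Y_j)\cdot D^j\bigr)=\bigl(\E f(Y_1)\bigr)^n .
\end{align}
In particular,
\begin{align}\label{eq:sumrule}
\E\Bigl|\sum_jD^j\Bigr|^2=\E\sum_j|D^j|^2 .
\end{align}
\end{theorem}

Thus the mean square of the net displacement equals the mean cost, exactly. By
conditioning on the sites, the same is true in the two-sample model.

\subsection{Proof strategy}

This subsection is informal. It answers two questions.
\begin{enumerate}
\item Why can the divergence-free part be computed at all?
\item Where does the second logarithm come from?
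\end{enumerate}

A matching is optimal when there are weights on the sites such that every sample
point lies in the Laguerre cell of its partner. These are the cells of the
semi-discrete problem studied in \cite{Fen26}. We show that the probability of
this event depends only on the cell masses as functions of the weights. For each
choice of weights, the displacement from the sites to their cells is a gradient,
and so it integrates to zero against a divergence-free field. These two facts give
\eqref{eq:identity}. As a result, the variables $v(Y_j)\cdot D^j$ behave like
martingale differences, and the law of their sum is governed by the sum of their
squares. The sum of squares is a much coarser quantity, for which the Coulomb
approximation is accurate enough.

Now consider the edges at distance $\rho$ from $z$. Relative to their common
drift, each component of their displacement has variance about
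$(\log\rho)/4\pi$. The kernel in \eqref{eq:height} has size $1/(2\pi\rho)$. The
two points $z,z'$ therefore contribute
\begin{align*}
2\int_1^r\frac{\log\rho}{4\pi}\,\frac{2\pi\rho\dd\rho}{(2\pi\rho)^2}
=\frac{\log^2r}{8\pi^2}.
\end{align*}
Two difficulties remain. First, the displacements have size $\sqrt{\log L}$, which
may be far larger than $r$. We handle this by viewing the matching from a sample
point and subtracting the field of the distant points. Second, the identity
evaluates the test field at the sample points, whereas $h_L$ evaluates it at the
sites. The difference is not negligible: it converges to a L\'evy area. We
identify the joint limit and show that this non-Gaussian term cancels.

Section~\ref{sec:exact} proves the exact identities. Section~\ref{sec:scales}
compares the displacement with the Coulomb field, uniformly in $L$.
Sections~\ref{sec:log} and \ref{sec:smooth} prove Theorems~\ref{thm:main} and
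\ref{thm:gff}. Appendix~\ref{app} derives an a priori bound from \cite{GH}. Apart
from that paper, the only result on random matching that we use is the mean cost
of \cite{AST19}, and only for the two-sample model.

\section{Exact identities}\label{sec:exact}

\subsection{The measure of the optimal configurations}

Fix distinct sites $x_1,\ldots,x_n$ in a torus of any dimension. Let $\mu$ be the
uniform probability measure and $\delta$ the diameter. For $\psi\in\R^n$, put
\begin{align*}
C_i(\psi):=\{y:\ |y-x_i|^2-\psi_i\le|y-x_k|^2-\psi_k\text{ for all }k\}.
\end{align*}
For $i\ne k$, the function $|y-x_i|^2-|y-x_k|^2$ is piecewise affine with nonzero
gradient. Hence the cells partition the torus up to a null set, and integrals over
them are continuous in $\psi$. Let $\mathcal P$ be the set of $(y_1,\ldots,y_n)$
for which $x_i\mapsto y_i$ is optimal. By linear programming duality, this holds
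if and only if some $\psi$ satisfies $y_i\in C_i(\psi)$ for all $i$.

The next proof selects a least dual potential. This device is also the starting
point of Mordant's treatment of the assignment problem with independent entries
\cite{Mor26}. The last step is the classical monotone construction of cells with
prescribed masses, as in \cite{OP88}.

\begin{lemma}\label{lem:volume}
Let $w_1,\ldots,w_n\ge0$ be bounded, and put
$a_i(\psi):=\int_{C_i(\psi)}w_i\dd\mu$. If $\sum_ia_i(\psi)=\lambda>0$ for all
$\psi$, then
\begin{align*}
\int_{\mathcal P}\prod_iw_i(y_i)\dd\mu^{\otimes n}=\frac{\lambda^n}{n!}.
\end{align*}
\end{lemma}

\begin{proof}
We may assume $\lambda=1$. Taking $\psi_i$ very large shows that $w_i$ is a
probability density. Let $y_i$ have density $w_i$ and let $t_i$ be uniform on
$(0,1)$, all independent. Put
\begin{align*}
A_i:=\{\psi:y_i\in C_i(\psi)\},\qquad A_i':=\{\psi:a_i(\psi)\ge t_i\}.
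\end{align*}
The integral to be computed is $\PP(\bigcap_iA_i\ne\varnothing)$.

Call a set of weights \emph{$i$-monotone} if it is closed, is invariant under
adding constants, is preserved by lowering coordinates other than $\psi_i$, and is
contained in $\{\psi_i\ge\max_k\psi_k-\delta^2\}$. Both $A_i$ and $A_i'$ are
$i$-monotone, and for every fixed $\psi$,
\begin{align}\label{eq:marginal}
\PP(\psi\in A_i)=a_i(\psi)=\PP(\psi\in A_i').
\end{align}
Fix $i$, and for each $k\ne i$ fix a $k$-monotone set $M_k$. The set
$M=\{\psi_i=0\}\cap\bigcap_{k\ne i}M_k$ is closed, bounded below, and stable under
coordinatewise minima. If it is nonempty, it therefore has a least element
$\psi^*$. An $i$-monotone set meets $M$ if and only if it contains $\psi^*$. By
\eqref{eq:marginal}, replacing $A_i$ by $A_i'$ does not change the conditional
probability of a nonempty intersection, given the other sets. Doing this for
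$i=1,\ldots,n$ gives
\begin{align*}
\PP\Bigl(\bigcap_iA_i\ne\varnothing\Bigr)
=\PP\bigl(\text{some $\psi$ has }a_i(\psi)\ge t_i\text{ for all }i\bigr).
\end{align*}

The last event forces $\sum_it_i\le1$. Conversely, suppose $\sum_it_i<1$. The set
of $\psi$ with $\psi_n=0$ and $a_i(\psi)\le t_i$ for $i<n$ is closed and nonempty.
It is bounded above, because $a_n>0$ on it. Choose a point of this set maximizing
$\sum_i\psi_i$. If $a_i<t_i$ for some $i<n$, we could raise $\psi_i$ slightly,
since this increases no other $a_k$. Hence $a_i=t_i$ for $i<n$, and then
$a_n>t_n$. The probability is thus the volume $1/n!$ of the simplex.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:identity}]
Put $w_i(y)=f(y)+v(y)\cdot[y-x_i]$. By symmetry and almost sure uniqueness, the
left side of \eqref{eq:identity} is $n!\int_{\mathcal P}\prod_iw_i$. The function
$\phi(y)=\min_i(|y-x_i|^2-\psi_i)$ is Lipschitz, with gradient $2[y-x_i]$ almost
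everywhere on $C_i(\psi)$. Therefore
\begin{align*}
\sum_i\int_{C_i(\psi)}w_i\dd\mu
=\int f\dd\mu+\frac12\int v\cdot\nabla\phi\dd\mu=\int f\dd\mu .
\end{align*}
Lemma~\ref{lem:volume} proves \eqref{eq:identity} for $f+c$ whenever the constant
$c$ is large. Both sides are polynomials in $c$, so it holds for $c=0$. Taking
$f=1$ and $v$ constant, and comparing the terms of degree two in $v$, gives
\eqref{eq:sumrule}.
\end{proof}

\subsection{Removing the field of distant points}

Call a finite family $(\xi_j)$ of bounded random variables \emph{multiplicative}
if $\E\prod_{j\in J}\xi_j=0$ for every nonempty set of indices $J$. We return to
$\T_L$, and write $B_R$ for the closed ball of radius $R$ about the origin.

\begin{corollary}\label{cor:mult}
Let $v$ be bounded and divergence-free.
\begin{enumerate}
\item[(i)] The family $(v(Y_j)\cdot D^j)_{j\ge1}$ is multiplicative.
\item[(ii)] Suppose that $v$ and a bounded function $f$ vanish outside $B_R$ and
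have integral zero. Put $b_R:=\sum_jK(Y_j-Y_1)\1_{\{|Y_j-Y_1|>R\}}$. Then
\begin{align*}
\xi_j:=f(Y_j-Y_1)+v(Y_j-Y_1)\cdot(D^j-b_R),\qquad j\ge2,
\end{align*}
is a multiplicative family.
\end{enumerate}
\end{corollary}

\begin{proof}
The pairs $(Y_j,D^j)$ are exchangeable. Apply \eqref{eq:identity} to
$\sum_kt_k(f_k,v_k)$ and extract the coefficient of $t_1\cdots t_n$. This gives
\begin{align*}
\E\prod_j\bigl(f_j(Y_j)+v_j(Y_j)\cdot D^j\bigr)=\prod_j\E f_j(Y_1).
\end{align*}
For $j\notin J$, take $v_j=0$ and let $f_j$ be arbitrary. It follows that
\begin{align}\label{eq:conditional}
\E\Bigl[\prod_{j\in J}\bigl(f(Y_j)+v(Y_j)\cdot D^j\bigr)\Bigm|(Y_k)_{k\notin J}\Bigr]=0
\qquad\text{if }\int f=0,\ \dv v=0 .
\end{align}
This proves (i). The left side of \eqref{eq:conditional}, viewed as an integral
over $(Y_j)_{j\in J}$, is continuous in $(f,v)$ for the $L^1$ norm. By
separability, the exceptional null set can be chosen independently of $(f,v)$.

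In (ii), the product over $J$ vanishes unless every $Y_j$ with $j\in J$ lies within
distance $R$ of $Y_1$. We may therefore omit the indices in $J$ from the sum
defining $b_R$, which makes it a function of $(Y_k)_{k\notin J}$. Now apply
\eqref{eq:conditional} to the translates by $Y_1$ of $f-v\cdot b_R$ and $v$.
\end{proof}

\subsection{Sums of multiplicative families}

Define Hermite polynomials by $\sum_mt^mH_m(S,V)/m!=e^{tS-t^2V/2}$. The next lemma
follows the product method of McLeish \cite{McL74}. For a more general form of its
first part, see \cite{GPRY24}.

\begin{lemma}\label{lem:hermite}
For a multiplicative family, put $S=\sum_j\xi_j$ and $V=\sum_j\xi_j^2$.
\begin{enumerate}
\item[(i)] For every even $p$, we have $\|S\|_p\le C_p\|V^{1/2}\|_p$.
\item[(ii)] Consider a sequence of such families. If $V$ is bounded in every $L^p$
and $\max_j|\xi_j|\to0$ in probability, then $\E H_m(S,V)\to0$ for all $m\ge1$.
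\end{enumerate}
\end{lemma}

\begin{proof}
Let $p_k=\sum_j\xi_j^k$. As formal power series,
\begin{align*}
\prod_j(1+t\xi_j)=\exp\Bigl(tS-\frac{t^2}2V+\sum_{k\ge3}\frac{(-1)^{k-1}t^k}kp_k\Bigr).
\end{align*}
For $m\ge1$, the coefficient of $t^m$ has mean zero. Since $|p_k|\le V^{k/2}$ for
$k\ge2$, this coefficient differs from $S^m/m!$ by at most
$C_m\sum_{i<m}|S|^iV^{(m-i)/2}$. H\"older's inequality gives (i). The coefficient
differs from $H_m(S,V)/m!$ only by monomials containing some $p_k$ with $k\ge3$.
As $|p_k|\le V^{(k-1)/2}\max_j|\xi_j|$, this gives (ii).
\end{proof}

\section{The displacement at all scales}\label{sec:scales}

In this section and the next we work in the grid model, with $L$ large. We write
$A=\OO(a)$ if $\|A\|_p\le C_pa$ for every finite $p$. Constants never depend on $L$
or on the points and scales under consideration. A \emph{dyadic} number is one of
$1,2,4,\ldots$.

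\subsection{Coulomb fields}

Put
\begin{align*}
U_x:=D_x-D_0,\qquad Z_x:=Y(x)-Y(0)=x+U_x .
\end{align*}
The field $(D_x)$ is stationary under translations of $\Lambda$. The marked sets
$\{(Z_x,D_x)\}_x$ and $\{(Y_j-Y_1,D^j)\}_j$ have the same law, since each is the
matching seen from the endpoint of a uniformly chosen edge. Two consequences will
be used throughout. The set $\{Z_x:x\ne0\}$ is distributed as $n-1$ independent
uniform points. Also, Corollary~\ref{cor:mult}(ii) and Lemma~\ref{lem:hermite}
apply to $f(Z_x)+v(Z_x)\cdot(D_x-b_R)$, $x\ne0$, where from now on
\begin{align*}
b_R:=\sum_xK(Z_x)\1_{\{|Z_x|>R\}} .
\end{align*}
If $\int g=0$, Rosenthal's inequality gives
\begin{align}\label{eq:rosenthal}
\sum_xg(Z_x)=\OO\bigl(\|g\|_{L^2}+\|g\|_\infty\bigr),
\end{align}
and the same bound holds for $\sum_jg(Y_j)$.

Fix a smooth nondecreasing function $\theta$, equal to $0$ on $[0,1]$ and to $1$ on
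$[2,\infty)$. For $1\le s\le L/100$, put
\begin{align*}
K_s(y):=K(y)-\bigl(1-\theta(|y|/s)\bigr)\kappa([y]),\qquad
\eta_s(y):=\frac{\theta'(|y|/s)}{2\pi s|y|}.
\end{align*}
For $s>L/100$, put $K_s=0$ and $\eta_s=1/n$. In both cases $\eta_s$ is an even
probability density, $K_s$ is odd and is the gradient of a smooth periodic
function, and
\begin{align}\label{eq:kernel}
\dv K_s=\eta_s-\frac1n,\qquad|\nabla^mK_s(y)|\le C_m(s+|y|)^{-1-m}.
\end{align}
For $s\le t$, the kernel $K_s-K_t$ vanishes outside $B_{100t}$. The Coulomb field
at scale $s$ is
\begin{align*}
F_s(y):=\sum_jK_s(Y_j-y).
\end{align*}
Let $y$ be deterministic, or equal to $Y(x)$ plus a deterministic vector. By
\eqref{eq:rosenthal},
\begin{align}\label{eq:band}
F_s(y)-F_t(y)=\OO\bigl(\sqrt{\log(2t/s)}\bigr),\qquad
b_{300s}-F_s(Y(0))=\OO(1),
\end{align}
and $\nabla^mF_s(y)=\OO(s^{-m})$ for $m=1,2$. Apply Sobolev's inequality on each
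square of a tiling of side $s$, and sum the $p$th moments with weights. This gives
$\sup_u(1+|u|/s)^{-1}|\nabla F_s(y+u)|=\OO(1/s)$. Hence, for any random vector $u$,
\begin{align}\label{eq:lip}
u=\OO(t),\quad t\le Cs\qquad\Longrightarrow\qquad F_s(y+u)-F_s(y)=\OO(t/s).
\end{align}

\subsection{Convexity and increments}

Optimal matching with quadratic cost is nearest-point projection onto an orbit of
the permutation group, a point of view used by Brenier \cite{Bre11}. It has the
following probabilistic consequence.

\begin{lemma}\label{lem:logconcave}
Let $A$ be a linear function of $(D_x)_{x\in\Lambda}$ with values in $\R$ or
$\R^2$. If $\PP(|A|\le a)\ge3/4$, then $A=\OO(a)$.
\end{lemma}

\begin{proof}
A vector $D\in\R^{2n}$ is the displacement of an optimal matching exactly when
\begin{align*}
\sum_x|D_x|^2\le\sum_x|x+D_x-\pi(x)-Lm_x|^2
\end{align*}
for all permutations $\pi$ of $\Lambda$ and all $m_x\in\Z^2$. Here we use Euclidean
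norms and fixed representatives of the sites. The terms quadratic in $D$ cancel,
so these conditions define a bounded convex set. The law of $D$ has constant
density $n!/n^n$ on it. Borell's lemma \cite{Bor74} now gives
$\PP(|A|>ta)\le Ce^{-ct}$.
\end{proof}

\begin{lemma}\label{lem:increments}
We have $U_x=\OO\bigl(\sqrt{\log(2+|x|)}\bigr)$ and $D_0=\OO(\sqrt{\log L})$.
\end{lemma}

\begin{proof}
Let $e$ be one of $(1,0),(0,1),(1,1)$. Exchanging the partners of $0$ and $e$ cannot
lower the cost, so $e\cdot U_e\ge-|e|^2$. Since $\E U_e=0$, we get
$\E|e\cdot U_e|\le4$. Lemma~\ref{lem:logconcave} then bounds the second moment.
With $\widehat D(q)=n^{-1}\sum_xe^{-iq\cdot x}D_x$, this reads
\begin{align*}
\sum_q|e^{iq\cdot e}-1|^2\,\E|e\cdot\widehat D(q)|^2\le C .
\end{align*}
Each of the three numbers $|e^{iq\cdot e}-1|$ is at most the sum of the other two.
So two of them are at least half the largest, and the corresponding vectors $e$
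form a basis. It follows that $\E|U_e|^2\le C$. Summing along a path and using
Lemma~\ref{lem:logconcave} gives $U_x=\OO(|x|)$.

By Lemma~\ref{lem:apriori}, the variables $D_0-F_1(Y(0))$ are tight as $L$ varies.
For $s=|x|\ge1$, write
\begin{align*}
U_x=\bigl[D_x-F_s(Y(x))\bigr]-\bigl[D_0-F_s(Y(0))\bigr]
+\bigl[F_s(Y(x))-F_s(Y(0))\bigr].
\end{align*}
By \eqref{eq:band}, the first two brackets are tight after division by
$\sqrt{\log2s}$. The third is $\OO(1)$ by \eqref{eq:lip}. Similarly,
$D_0/\sqrt{\log L}$ is tight. Lemma~\ref{lem:logconcave} finishes the proof.
\end{proof}

\subsection{Estimates at one scale}

Say that a smooth function or vector field $g$ \emph{has scale $s\ge1$} if it
vanishes outside $B_{300s}$ and $|\nabla^mg|\le Cs^{-1-m}$ for $m\le2$. Put
\begin{align*}
M_p:=1+\|D_0-F_1(Y(0))\|_p .
\end{align*}
This is finite for each $L$. We will show that it is bounded.

\begin{lemma}\label{lem:onescale}
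Let $g$ be an odd function and let $v$ be a divergence-free field of integral
zero, both of scale $s$. For even $p$,
\begin{align}
\Bigl\|\sum_x\nabla g(x)\cdot U_x-\sum_xg(Z_x)\Bigr\|_p&\le C_p\frac{\log2s}s,
\label{eq:long}\\
\Bigl\|\sum_xv(x)\cdot U_x\Bigr\|_p&\le C_pM_{2p}\log2s .\label{eq:trans}
\end{align}
\end{lemma}

\begin{proof}
Put $\lambda_x=\sqrt{\log(2s+|x|)}$ and $w_x=(1+|x|/s)^{-3}(1+\lambda_x/s)^3$. Since
$1+|x|/s\le(1+|x+u|/s)(1+|u|/s)$, Lemma~\ref{lem:increments} shows that
$\nabla^mg$ and $\nabla^mv$ are $\OO(s^{-1-m}w_x)$, uniformly on the segment from
$x$ to $x+U_x$. Moreover, $\sum_x(w_x+w_x^2)\lambda_x^j\le C_js^2(\log2s)^{j/2}$.

Because $g$ is odd, $\sum_xg(x)=0$. Taylor's formula to second order now gives
\eqref{eq:long}.

Let $b=b_{300s}$. By \eqref{eq:band} and Lemma~\ref{lem:increments},
$\|D_x-b\|_{2p}\le C_pM_{2p}\lambda_x$. Write
\begin{align*}
\sum_xv(x)\cdot U_x=\sum_xv(Z_x)\cdot(D_x-b)
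-\sum_x\bigl(v(Z_x)-v(x)\bigr)\cdot(D_x-b)-(D_0-b)\cdot\sum_xv(x).
\end{align*}
In the first sum, estimate the term $x=0$ directly and apply
Lemma~\ref{lem:hermite}(i) to the others. Its $L^p$ norm is at most
\begin{align*}
C_p\Bigl(\sum_x\|v(Z_x)\|_{2p}^2\|D_x-b\|_{2p}^2\Bigr)^{1/2}
\le C_pM_{2p}\sqrt{\log2s}.
\end{align*}
The second sum has norm at most $C_pM_{2p}\sum_xs^{-2}w_x\lambda_x^2$. For the third
term, comparison with $\int v=0$ gives $|\sum_xv(x)|\le C$. This proves
\eqref{eq:trans}.
\end{proof}

\subsection{Comparison with the Coulomb field}

Define the local average
\begin{align*}
\overline D_s(x):=D_x+\sum_{w\in\Lambda}\eta_s(w)(D_{x+w}-D_x).
\end{align*}

\begin{proposition}\label{prop:linear}
We have $M_p\le C_p$. In particular, for all $s\ge1$,
\begin{align}\label{eq:linear}
D_x-F_s(Y(x))=\OO\bigl(\sqrt{\log2s}\bigr).
\end{align}
Moreover, for dyadic $s\le L/100$,
\begin{align}\label{eq:linear-average}
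\overline D_s(x)-F_s(Y(x))=\OO(s^{-1/2}).
\end{align}
\end{proposition}

\begin{proof}
We may take $x=0$. For dyadic $s\le L/100$, let $k=K_s-K_{2s}$ and
\begin{align*}
E_s:=\overline D_s(0)-\overline D_{2s}(0)-(F_s-F_{2s})(Y(0))
=\sum_x\dv k(x)\,U_x-\sum_xk(Z_x).
\end{align*}
Lemma~\ref{lem:increments} and \eqref{eq:band} give $E_s=\OO(\sqrt{\log2s})$. Let
$\mathbf e_a$ be a coordinate vector. Since $k$ is a gradient, the field
$v=s\bigl((\dv k)\mathbf e_a-\nabla k^a\bigr)$ is divergence-free. It has integral
zero and scale $s$. Applying Lemma~\ref{lem:onescale} to $g=k^a$ and $v$ yields
\begin{align}\label{eq:Es}
\|E_s\|_p\le C_pM_{2p}\frac{\log2s}s .
\end{align}

For $s>L/100$ we have $F_s=0$ and $\overline D_s=n^{-1}\sum_xD_x$. By
\eqref{eq:sumrule} and Lemmas~\ref{lem:logconcave} and \ref{lem:increments}, this
average is $\OO(\sqrt{\log L}/L)$. Hence, for dyadic $s\le L/100$,
\begin{align}\label{eq:telescope}
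\overline D_s(0)-F_s(Y(0))=\sum_{\substack{t\text{ dyadic}\\ s\le t\le L/100}}E_t
+\OO\bigl(\sqrt{\log L}/L\bigr).
\end{align}
Take $s=1$, and note that $D_0-\overline D_1(0)=\OO(1)$. The interpolation inequality
$\|E_t\|_{2p}\le\|E_t\|_p^{1/3}\|E_t\|_{4p}^{2/3}$ and \eqref{eq:Es} give
\begin{align*}
M_{2p}\le C_p+C_pM_{2p}^{1/3}\sum_{t\text{ dyadic}}t^{-1/3}\log2t .
\end{align*}
Thus $M_{2p}\le C_p$. Now \eqref{eq:linear} follows from \eqref{eq:band}, and
\eqref{eq:linear-average} follows from \eqref{eq:Es} and \eqref{eq:telescope}.
\end{proof}

\section{The squared-logarithm law}\label{sec:log}

Write $z_1=z$ and $z_2=z'$, with signs $\epsilon_1=1$ and $\epsilon_2=-1$. By
stationarity we may assume $z_2=(\frac12,\frac12)$. Put $T=\log r$, and choose
dyadic numbers $\ell\in[T^3,2T^3)$ and $R\in[rT,2rT)$. We allow $R>L/100$. Define
\begin{align*}
k:=K_\ell-K_R,\qquad v(y):=\sum_{i=1}^2\epsilon_i\,k(y-z_i)^\perp,\qquad
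\varrho(y):=\min_i|y-z_i|,\qquad\omega:=\ell+\varrho .
\end{align*}
The field $v$ is divergence-free, has integral zero, and vanishes outside
$B_{200R}$. It satisfies $|\nabla^mv|\le C_m\omega^{-1-m}$. Put
\begin{align*}
b:=b_{300R},\qquad S:=\frac1T\sum_{x\ne0}v(Z_x)\cdot(D_x-b),\qquad
\Phi(y):=\sum_{x\ne0}k(Z_x-y).
\end{align*}

If $|x|>300R$, then $v(x)=0$, and $Z_x\in B_{200R}$ forces $|U_x|\ge|x|/3$. By
Lemma~\ref{lem:increments}, this has probability at most $C_p|x|^{-p}$ for every
$p$. Such sites contribute $\OO(1/R)$ to the sums below, so we restrict our
estimates to $|x|\le300R$. In this range,
\begin{align}\label{eq:range}
U_x,\ D_x-b,\ \Phi(x)=\OO(\sqrt T),\qquad
\sum_x\omega(x)^{-2}\le CT,\qquad\sum_x\omega(x)^{-3}\le\frac C\ell .
\end{align}
Also, $\omega^{-1}\le\omega(x)^{-1}(1+|U_x|/\ell)=\OO(\omega(x)^{-1})$ on the segment
from $x$ to $x+U_x$. This controls all Taylor remainders.

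\subsection{Truncation}

\begin{lemma}\label{lem:truncation}
We have
\begin{align*}
h_L(z)-h_L(z')=TS-\sum_x\bigl(v(Z_x)-v(x)\bigr)\cdot(D_x-b)+\OO(\log^2T).
\end{align*}
\end{lemma}

\begin{proof}
The grid is symmetric about $z_i$, so $\sum_xg(x-z_i)=0$ for every odd $g$. We may
therefore subtract any constant vector from $D$ in each part of the decomposition
\begin{align*}
K=(K-K_1)+\sum_{s<\ell}(K_s-K_{2s})+k+\sum_{s\ge R}(K_s-K_{2s}),
\end{align*}
where $s$ is dyadic. The first part involves boundedly many sites and contributes
$\OO(1)$ to $h_L(z_i)$. By \eqref{eq:trans}, applied at a site next to $z_i$, each
scale $s<\ell$ contributes $\OO(\log2s)$. For $s\ge R$, the difference of the two
kernels centered at $z_1$ and $z_2$ is $r/s$ times a field of scale $s$. These
scales contribute $\OO\bigl(\sum_{s\ge R}(r/s)\log s\bigr)=\OO(1)$. Hence
\begin{align*}
h_L(z)-h_L(z')=\sum_xv(x)\cdot(D_x-b)+\OO(\log^2T).
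\end{align*}
The term $x=0$ omitted from $TS$ is $\OO(\sqrt T/\ell)$.
\end{proof}

\subsection{From sites to sample points}

With summation over the coordinate indices $a$ and $c$, put
\begin{align*}
Q:=\int_{\T_L}\partial_av^c\,\Phi^a\Phi^c\dd y .
\end{align*}

\begin{lemma}\label{lem:toQ}
We have
$\E\bigl|\sum_x(v(Z_x)-v(x))\cdot(D_x-b)-Q\bigr|\le C\sqrt{T\log T}$.
\end{lemma}

\begin{proof}
We first claim that, for every stationary field $(\Psi_x)_{x\in\Lambda}$,
\begin{align}\label{eq:CZ}
\Bigl\|\sum_x\partial_av^c(x)\Psi_x\Bigr\|_2\le C\|\Psi_0\|_2 .
\end{align}
By Fourier expansion, it suffices to bound $\sum_x\partial_av^c(x)e^{iq\cdot x}$ for
the frequencies $q\in[-\pi,\pi]^2$ of the grid. Split $k$ into dyadic pieces. The
derivative of the piece of scale $s$ has integral zero, so that piece contributes at
most $C(s^{-1}+s|q|)$. Summation by parts bounds the same contribution by $C/(s|q|)$.
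The minimum of these two bounds has a bounded sum over dyadic $s$. This proves
\eqref{eq:CZ}.

Let $b'=F_R(Y(0))$. Replacing $b$ by $b'$ changes the sum in the statement by
$(b-b')\cdot\sum_xv(Z_x)=\OO(\sqrt T)$. Taylor's formula then turns it into
\begin{align*}
\sum_x\partial_av^c(x)\,U_x^a\,(D_x-b')^c+\OO(T^{3/2}/\ell).
\end{align*}
Introduce the stationary fields
\begin{align*}
A_x:=D_x-F_R(Y(x)),\qquad\widetilde A_x:=(F_\ell-F_R)(Y(x)).
\end{align*}
Both are $\OO(\sqrt T)$, and $A_x-\widetilde A_x=\OO(\sqrt{\log T})$ by
\eqref{eq:linear}. By \eqref{eq:lip}, $D_x-b'=A_x+\OO(|x|/R)$. Since
$\sum_x\omega(x)^{-2}|x|/R\le C(1+rT/R)\le C$, our sum equals
\begin{align*}
\sum_x\partial_av^c(x)(A_x-A_0)^aA_x^c+\OO(\sqrt T).
\end{align*}
Apply \eqref{eq:CZ} to $A^aA^c-\widetilde A^a\widetilde A^c$, to $A^c$, and to
$A^c-\widetilde A^c$. It shows that replacing $A$ by $\widetilde A$ costs at most
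$C\sqrt{T\log T}$ in $L^1$.

Finally, \eqref{eq:lip} gives
\begin{align}\label{eq:Phi}
\widetilde A_x=\Phi(Z_x)+k(-Z_x)=\Phi(x)+\OO(\sqrt T/\ell).
\end{align}
We may therefore replace $\widetilde A_x$ by $\Phi(x)$, and the sum by an integral,
at a cost $\OO(T^2/\ell)$. The result is $Q-\Phi^a(0)\int\partial_av\cdot\Phi$. The
last integral vanishes, since $\Phi$ is a gradient and $\partial_av$ is
divergence-free.
\end{proof}

\subsection{The quadratic term is a L\'evy area}

Consider the disjoint annuli $\mathcal A_i=\{\ell\le|y-z_i|\le r/4\}$. Put
$\kappa_i(y)=\kappa(y-z_i)\1_{\mathcal A_i}(y)$. On the annuli, measure time from the
outside inward by $\tau(y)=T^{-1}\log\bigl(r/(4\varrho(y))\bigr)\in[0,1]$. Define
\begin{align*}
\beta_i(u):=\frac1{\sqrt T}\sum_{x\ne0}\kappa_i(Z_x)\1_{\{\tau(Z_x)\le u\}},\qquad
I:=\sum_i\epsilon_i\int_0^1\beta_i(u-)\cdot\dd\beta_i(u)^\perp .
\end{align*}
For $2\ell\le|y-z_i|\le r/4$, we have $k(y-z_i)=\kappa(y-z_i)+O(1/r)$. Only
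$O(\log T)$ other dyadic scales meet the support. Hence
\begin{align}\label{eq:annuli}
\|k(\cdot-z_i)-\kappa_i\|_{L^2}^2\le C\log T,\qquad
\Bigl\|v-\sum_i\epsilon_i\kappa_i^\perp\Bigr\|_{L^2}^2\le C\log T .
\end{align}

\begin{lemma}\label{lem:area}
We have $\E(Q-TI)^2\le CT\log T$.
\end{lemma}

\begin{proof}
Suppose a symmetric kernel $q$ satisfies $\int q(y,y')\dd y'=0$ and
$\int q(y,y)\dd y=0$. For at most $n$ independent uniform points $\zeta_j$,
\begin{align}\label{eq:ustat}
\E\Bigl(\sum_{j,j'}q(\zeta_j,\zeta_{j'})\Bigr)^2
\le2\iint q(y,y')^2\dd y\dd y'+\int q(y,y)^2\dd y .
\end{align}
Both $Q$ and $TI$ are sums of this form. For $Q$, the two conditions follow from
$\int k=0$ and $\int\nabla v=0$. The kernel $q^\circ$ of $TI$ vanishes on the diagonal
and satisfies
\begin{align*}
2q^\circ(y,y')=\sum_i\epsilon_i\kappa_i(y)^\perp\cdot\kappa_i(y'),
\qquad\varrho(y)<\varrho(y').
\end{align*}

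For any smooth gradient field $\Phi$, integration by parts gives
$\int\partial_av^c\Phi^a\Phi^c=-\int(v\cdot\Phi)\dv\Phi$, because
$\int v\cdot\nabla|\Phi|^2=0$. By \eqref{eq:kernel}, the kernel of $Q$ is therefore
$q_\ell-q_R$, where
\begin{align*}
2q_s(y,y')=\int v(x)\cdot\bigl[\eta_s(y-x)k(y'-x)+\eta_s(y'-x)k(y-x)\bigr]\dd x .
\end{align*}
Both kernels vanish unless $|y|,|y'|\le CR$. If $R>L/100$, then $\eta_R$ is constant
and $q_R=0$. Otherwise,
\begin{align*}
|q_R(y,y')|\le CR^{-2}\Bigl(\log\frac{CR}{\omega(y)}+\log\frac{CR}{\omega(y')}\Bigr),
\end{align*}
and $q_R$ contributes $O(1)$ to the right side of \eqref{eq:ustat}.

It remains to compare $q_\ell$ with $q^\circ$. Write $\omega=\omega(y)$ and
$\omega'=\omega(y')$, and assume $\omega\le\omega'$. As $k$ is odd and $\eta_\ell$ is
even, we may replace $v(x)$ by $v(x)-v(y)$ in the formula for $q_\ell$. On the support
of the integrand, $\omega(x)\ge\omega/3$, so $|v(x)-v(y)|\le C|x-y|\omega^{-2}$. In the
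first term we use $|x-y|\le2\ell$ and $|k|\le C/\ell$. In the second we use
$|x-y||k(y-x)|\le C$. We obtain
\begin{align}\label{eq:qbound}
|q_\ell(y,y')|\le C\omega^{-2}.
\end{align}
This bounds the diagonal term in \eqref{eq:ustat} by a constant. It also gives
$|q_\ell-q^\circ|\le C\omega'^{-2}$ when $\omega'\le100\,\omega$.

Suppose $\omega'>100\,\omega$, and let $z_i$ be the center nearest to $y$. The second
term of $q_\ell$ is $O(\omega'^{-2})$. In the first term,
$|k(y'-x)-k(y'-z_i)|\le C\omega/\omega'^2$. Thus
\begin{align*}
2(q_\ell-q^\circ)(y,y')=(\eta_\ell*v)(y)\cdot k(y'-z_i)
-\epsilon_i\kappa_i(y)^\perp\cdot\kappa_i(y')+O(\omega'^{-2}).
\end{align*}
All four factors have squared $L^2$ norm at most $CT$, and
$\|\eta_\ell*v-v\|_{L^2}\le C$. By \eqref{eq:annuli}, the difference of the two
products has squared norm at most $CT\log T$. Finally,
$\iint_{\omega\le\omega'\le CR}\omega'^{-4}\le CT$. The lemma follows from
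\eqref{eq:ustat}.
\end{proof}

Lemmas~\ref{lem:truncation}--\ref{lem:area} together show that
\begin{align}\label{eq:reduction}
\frac{h_L(z)-h_L(z')}T-(S-I)\longrightarrow0\qquad\text{in }L^1 .
\end{align}

\subsection{The sum of squares}

Fix $t\in\R$ and $\gamma_1,\gamma_2\in C_c^\infty((0,1);\R^2)$. Put
\begin{align*}
f:=T^{-1/2}\sum_i\gamma_i(\tau)\cdot\kappa_i,\qquad
\xi_x:=f(Z_x)+\frac tT\,v(Z_x)\cdot(D_x-b),\quad x\ne0 .
\end{align*}
For large $r$, the function $f$ is smooth, has integral zero, and satisfies
$|\nabla^mf|\le C_mT^{-1/2}\omega^{-1-m}$. Corollary~\ref{cor:mult}(ii) applies, and
\begin{align*}
\sum_{x\ne0}\xi_x=tS+\sum_i\int_0^1\gamma_i\cdot\dd\beta_i .
\end{align*}

\begin{lemma}\label{lem:squares}
Let $V=\sum_{x\ne0}\xi_x^2$ and $\sigma^2=1/(8\pi^2)$. Then $V=\OO(1)$ and, in
probability,
\begin{align*}
\max_x|\xi_x|\to0,\qquad
V-\frac1{4\pi}\sum_i\int_0^1|\gamma_i-t\epsilon_i\beta_i^\perp|^2\dd u\to t^2\sigma^2 .
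\end{align*}
\end{lemma}

\begin{proof}
By \eqref{eq:range}, $\xi_x=\OO(T^{-1/2}\omega(x)^{-1})$. This gives $V=\OO(1)$ and
$\E\sum_x\xi_x^4\to0$.

The proof of Lemma~\ref{lem:toQ}, including \eqref{eq:Phi}, shows that
$D_x-b=\Phi(x)+\OO(\sqrt{\log T})$. We substitute this into $\xi_x$, replace $Z_x$ by
$x$ in $f$ and $v$, and replace the sum by an integral. We then use
\eqref{eq:annuli} to replace $v$. Each step changes $V$ by $o(1)$ in $L^1$. Thus
\begin{align*}
V=\sum_i\int_{\mathcal A_i}\Bigl(f+\frac{t\epsilon_i}T\kappa_i^\perp\cdot\Phi\Bigr)^2\dd y+o(1).
\end{align*}

For $y\in\mathcal A_i$, write $y=z_i+\rho e$ with $|e|=1$, and $u=\tau(y)$. Put
\begin{align*}
N(y):=\sum_{x\ne0}\kappa(Z_x-y)\1_{\{1\le|Z_x-y|\le\rho/T\}} .
\end{align*}
We claim that
\begin{align}\label{eq:split}
\Phi(y)=\sqrt T\,\beta_i(u)+N(y)+\OO(\sqrt{\log T}).
\end{align}
The difference is a sum $\sum_{x\ne0}g(Z_x)$, where $g$ is bounded and has integral
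zero. The distances from $y$ in the ranges $[1,2\ell]$, $[\rho/T,4\rho]$ and
$[r/8,CR]$ each contribute $O(\log T)$ to $\|g\|_{L^2}^2$. Elsewhere the kernels
cancel, up to terms of bounded $L^2$ norm. So \eqref{eq:rosenthal} gives
\eqref{eq:split}.

The variable $e^\perp\cdot N(y)$ is centered, is $\OO(\sqrt T)$, and has variance
$(1-u)T/4\pi+O(\log T)$. If two points of the circle of radius $\rho$ are more than
$2\rho/T$ apart, the two kernels have disjoint supports. The corresponding variables
are then uncorrelated, and their squares have covariance $O(T^2/n)$. The remaining
pairs form a fraction $O(1/T)$ of all pairs. Writing $\langle\cdot\rangle$ for the
average over $e$, we conclude that, with errors measured in $L^2$,
\begin{align*}
\bigl\langle e\,(e^\perp\cdot N)\bigr\rangle=O(1),\qquad
\bigl\langle(e^\perp\cdot N)^2\bigr\rangle=\frac{(1-u)T}{4\pi}+O(\sqrt T).
\end{align*}

Now use \eqref{eq:split}, the identity $e^\perp\cdot\beta_i=-e\cdot\beta_i^\perp$, and
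$2\pi\rho\,|\mathrm d\rho|/(T(2\pi\rho)^2)=|\mathrm du|/2\pi$. The variable $u$ ranges
over $[0,1-o(1)]$, and we find
\begin{align*}
V&=\sum_i\frac1{2\pi}\int\Bigl\langle\Bigl(e\cdot(\gamma_i-t\epsilon_i\beta_i^\perp)
+\frac{t\epsilon_i}{\sqrt T}\,e^\perp\cdot N\Bigr)^2\Bigr\rangle\dd u+o(1)\\
&=\sum_i\frac1{2\pi}\int_0^1\Bigl(\frac12|\gamma_i-t\epsilon_i\beta_i^\perp|^2
+\frac{t^2(1-u)}{4\pi}\Bigr)\dd u+o(1).
\end{align*}
The last terms add up to $t^2/(8\pi^2)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition on the annulus, if any, containing each point $Z_x$, and on its distance to
the center. The angles are then independent and uniform. Thus $(\beta_1,\beta_2)$ is a
martingale with independent increments, and its jumps are at most $T^{-1/2}/\ell$. Its
coordinates are conditionally uncorrelated. Each coordinate of $\beta_i(u)$ has
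conditional variance
\begin{align*}
\frac1{2T}\sum_{x\ne0}|\kappa_i(Z_x)|^2\1_{\{\tau(Z_x)\le u\}}\longrightarrow\frac u{4\pi}
\qquad\text{in }L^2 .
\end{align*}
We apply the martingale invariance principle. Stochastic integrals against
martingales with uniformly bounded jumps converge jointly with their integrands and
integrators \cite[Theorem~2.2]{KP91}. Hence
\begin{align*}
(\beta_1,\beta_2,I)\Longrightarrow(W_1,W_2,\mathcal I),\qquad
\mathcal I=-\sum_i\epsilon_i\int_0^1W_i^\perp\cdot\dd W_i ,
\end{align*}
where $W_1,W_2$ are independent planar Brownian motions with covariance
$(u/4\pi)\operatorname{Id}$ at time $u$.

By Lemmas~\ref{lem:hermite}(i) and \ref{lem:squares}, $S=\OO(1)$. Let
$(S_\infty,W,\mathcal I)$ be a subsequential limit in law of $(S,\beta,I)$.
Lemmas~\ref{lem:hermite}(ii) and \ref{lem:squares}, with uniform integrability, give
\begin{align}\label{eq:limit}
\E H_m\Bigl(tS_\infty+\sum_i\int\gamma_i\cdot\dd W_i,\
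\frac1{4\pi}\sum_i\int|\gamma_i-t\epsilon_iW_i^\perp|^2\dd u+t^2\sigma^2\Bigr)=0
\end{align}
for all $m\ge1$, $t$ and $\gamma$.

Let $\mathcal N$ be a standard Gaussian variable independent of $W$. Then
\eqref{eq:limit} also holds with $\mathcal I+\sigma\mathcal N$ in place of $S_\infty$.
Indeed, the first argument becomes the terminal value of a continuous martingale $M$
whose bracket is the second argument, and $H_m(M,\langle M\rangle)$ is a martingale.

We show that \eqref{eq:limit} determines $\E[S_\infty^a\mid W]$, by induction on
$a\ge1$. Take $m=a+j$ with $j\ge0$. The coefficient of $t^a$ in \eqref{eq:limit} is
\begin{align*}
\binom{a+j}a\,\E\Bigl[S_\infty^a\,H_j\Bigl(\sum_i\int\gamma_i\cdot\dd W_i,\
\frac1{4\pi}\sum_i\int|\gamma_i|^2\Bigr)\Bigr],
\end{align*}
plus expectations of lower powers of $S_\infty$ against explicit functions of $W$. The
latter are known by induction. As $j$ and $\gamma$ vary, the Hermite variables above
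span a dense subspace of the square-integrable functions of $W$. This completes the
induction.

Thus, given $W$, the variable $S_\infty$ has the moments of $N(\mathcal I,\sigma^2)$,
and therefore has this law. Consequently $S-I\Longrightarrow N(0,\sigma^2)$, and
\eqref{eq:reduction} proves the convergence in law. Finally, $h_L(z)-h_L(z')$ is linear
in $D$. By Lemma~\ref{lem:logconcave}, tightness implies that
$(h_L(z)-h_L(z'))/T$ is bounded in every $L^p$. Hence all moments converge.
\end{proof}

\section{Smooth test fields}\label{sec:smooth}

We now treat both models. Put $T=\log L$, choose a dyadic $\ell\in[T^3,2T^3)$, and let
$v(y)=L^{-1}v_0(y/L)$. In the grid model, put $F=F_\ell$. In the two-sample model, put
\begin{align*}
F(y):=\sum_j\bigl(K_\ell(Y_j-y)-K_\ell(X_j-y)\bigr).
\end{align*}

\begin{lemma}\label{lem:both}
In both models, $n^{-1}\sum_j|D^j|^2=\OO(T)$ and $\E|D^1-F(Y_1)|^2=o(T)$.
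\end{lemma}

\begin{proof}
For the grid, use Lemma~\ref{lem:increments} and \eqref{eq:linear}. For two samples,
the first claim follows by matching both samples to the grid and using the triangle
inequality.

By \cite{AST19}, the expected squared Wasserstein distance between two independent
empirical measures on the unit two-torus is asymptotic to $(\log n)/(2\pi n)$. In our
units, $\E|D^1|^2\sim T/\pi$. Direct computation gives
$\E|F(Y_1)|^2=(2-1/n)\|K_\ell\|_{L^2}^2\sim T/\pi$.

For the cross term, write $K_\ell=-\nabla G_\ell$ with $\int G_\ell=0$. Then
$F=\nabla\psi$, where $\psi=\sum_j(G_\ell(Y_j-\cdot)-G_\ell(X_j-\cdot))$. At each point,
$\nabla F$ is a sum of independent centered terms bounded by $C\ell^{-2}$, with total
variance at most $C\ell^{-2}$. Bernstein's inequality on a net of spacing $L^{-3}$ gives
$\|\nabla F\|_\infty=\OO(\sqrt T/\ell)$. Taylor's formula along the edges now yields
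\begin{align*}
\E\,F(Y_1)\cdot D^1=\E\bigl[\psi(Y_1)-\psi(X_1)\bigr]+O(T^{3/2}/\ell)
=2G_\ell(0)+o(1)\sim T/\pi .
\end{align*}
Expanding the square proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gff}]
The variables $\xi_j=T^{-1/2}v(Y_j)\cdot D^j$ form a multiplicative family by
Corollary~\ref{cor:mult}(i). In the two-sample model, we condition on the sites to see
this. Since $|v|^2\le C/n$, Lemma~\ref{lem:both} gives $V=\sum_j\xi_j^2=\OO(1)$.

Define $N$ in the same way as $F$, but with the kernel $\kappa(y)\1_{\{1\le|y|\le L/T\}}$.
Put $\widetilde\xi_j=T^{-1/2}v(Y_j)\cdot N(Y_j)$. We have
$\E|F(Y_1)-N(Y_1)|^2\le C\log T$, so Lemma~\ref{lem:both} gives
$\E\sum_j(\xi_j-\widetilde\xi_j)^2\to0$. Moreover, $\E\sum_j\widetilde\xi_j^4\le C/n$, and
\begin{align*}
\E[\widetilde\xi_1^2\mid Y_1]=\Bigl(\frac\alpha{4\pi}+o(1)\Bigr)|v(Y_1)|^2 .
\end{align*}
Given $Y_1,Y_2$ at distance more than $2L/T$, the two kernels have disjoint supports.
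The conditional mean of $\widetilde\xi_1^2\widetilde\xi_2^2$ is then
$((\alpha/4\pi)^2+o(1))|v(Y_1)|^2|v(Y_2)|^2$. The other case has probability $O(T^{-2})$,
and there the conditional mean is $O(n^{-2})$. Therefore, in probability,
\begin{align*}
V\to\frac\alpha{4\pi}\int|v_0|^2,\qquad\max_j|\xi_j|\to0 .
\end{align*}
When $V$ converges to a constant, the relations in Lemma~\ref{lem:hermite}(ii) identify
the limiting moments recursively as Gaussian moments. Hence
\begin{align}\label{eq:Yversion}
T^{-1/2}\sum_jv(Y_j)\cdot D^j\Longrightarrow N\Bigl(0,\frac\alpha{4\pi}\int|v_0|^2\Bigr).
\end{align}
In the two-sample model, exchanging the two samples turns this into the assertion of the
theorem.

In the grid model, we must compare \eqref{eq:Yversion} with the sum over sites. By
Taylor's formula,
\begin{align*}
\sum_x\bigl(v(Y(x))-v(x)\bigr)\cdot D_x=\sum_x\partial_av^c(x)D_x^aD_x^c+\OO(T^{3/2}/L).
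\end{align*}
We show that this is $O(\log T)$ in $L^1$. Note that $|\nabla v|\le C/n$. Put
$P_x=D_x-\overline D_\ell(x)$, which is $\OO(\sqrt{\log T})$ by
Lemma~\ref{lem:increments}. By \eqref{eq:linear-average} and \eqref{eq:lip},
$D_x=F_\ell(x)+P_x+\OO(\ell^{-1/2})$. Since $F_\ell-F_{\ell^2}=\OO(\sqrt{\log T})$, we have
at each site
\begin{align*}
D^aD^c=F_\ell^aF_\ell^c+P^aF_{\ell^2}^c+F_{\ell^2}^aP^c+\OO(\log T).
\end{align*}
For a mixed term, let $A$ be the relevant component of $\nabla v\otimes F_{\ell^2}$. Its
increments over distances at most $2\ell$ are $\OO(1/(n\ell))$. Summation by parts gives
\begin{align*}
\sum_xP_xA_x=-\sum_xD_x\sum_w\eta_\ell(w)(A_{x+w}-A_x)=\OO(\sqrt T/\ell).
\end{align*}
The remaining term is $\int\partial_av^cF_\ell^aF_\ell^c+\OO(1)$. This integral is the
quadratic form in the proof of Lemma~\ref{lem:area}, with $k=K_\ell$ and $q_R=0$. Now
$|v(x)-v(y)|\le C|x-y|/L^2$, so the proof of \eqref{eq:qbound} gives $|q_\ell|\le C/L^2$.
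By \eqref{eq:ustat}, the integral is bounded in $L^2$. This proves the first assertion for
the grid.

Finally, let $\phi$ be smooth and have mean zero on the unit torus. By \eqref{eq:height},
\begin{align*}
\int h_L(Lz)\phi(z)\dd z=\frac1L\sum_xv_0(x/L)\cdot D_x,\qquad
v_0=-\bigl(\nabla(-\Delta)^{-1}\phi\bigr)^\perp .
\end{align*}
Since $\int|v_0|^2=\int\phi\,(-\Delta)^{-1}\phi$ and $h_L$ has mean zero, the second
assertion follows.
\end{proof}

\appendix
\section{A uniform a priori estimate}\label{app}

Consider the semi-discrete transport from Lebesgue measure to $\sum_j\delta_{Y_j}$, lifted
periodically to $\R^2$. The optimal map is $\nabla\varphi$, where $\varphi$ is convex,
$\varphi-|x|^2/2$ is periodic, and $\varphi$ is unique up to a constant \cite{CE99}. Let
$\varphi^*$ be its Legendre transform. The barycenter $\bar x_j$ of the cell sent to $Y_j$
belongs to $\partial\varphi^*(Y_j)$.

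Let $\chi\ge0$ be the smooth radial probability density in $B_1$ fixed in \cite{GH}, and
put $F_\chi(y)=\sum_j(\chi*K)(Y_j-y)$. We use the following theorem of Goldman and Huesmann.
For all sufficiently large $L$, the stationary field
\begin{align}\label{eq:GH}
\mathcal E(y):=\sum_j\chi(Y_j-y)\bigl(Y_j-\bar x_j-F_\chi(y)\bigr)
\qquad\text{satisfies}\qquad\E|\mathcal E(0)|^2\le C .
\end{align}
This is the annealed estimate stated in the introduction of \cite{GH} and proved in its
Section~4, with $d=2$, $r=1$ and $p=2$. In their notation, $F_\chi=-\nabla u_1^{1,L}$.

\begin{lemma}\label{lem:apriori}
In the grid model, the variables $D_0-F_1(Y(0))$ are tight as $L\to\infty$.
\end{lemma}

\begin{proof}
Put $\Gamma(x,y)=\varphi(x)+\varphi^*(y)-x\cdot y\ge0$. It differs from $|x-y|^2/2$ by a
periodic function of $x$ plus a periodic function of $y$. So the optimal matching also
minimizes the sum of $\Gamma$ over its edges. By Birkhoff's theorem, it does at least as
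well as the fractional matching that sends $x$ to $\nabla\varphi(x+u)$, with $u$ uniform in
$\square=(-\frac12,\frac12)^2$. Jensen's inequality and integration by parts give
\begin{align*}
\int_\square\Gamma\bigl(x,\nabla\varphi(x+u)\bigr)\dd u
&=\int_\square\bigl(\varphi(x)-\varphi(x+u)+u\cdot\nabla\varphi(x+u)\bigr)\dd u\\
&\le\int_\square u\cdot\nabla\varphi(x+u)\dd u\le\frac18\,\Delta\varphi(x+\square).
\end{align*}
The measure $\Delta\varphi$ has mass $2n$ per period. Summing over $x$ and using
stationarity gives $\E\,\Gamma(0,D_0)\le1/4$.

Next put $o(y)=\operatorname{diam}\partial\varphi^*(y+B_2)$. Every convex function $g$ on
$\R^2$ satisfies
\begin{align*}
\operatorname{diam}\partial g(B_3)\le C\,\Delta g(B_6).
\end{align*}
To see this, subtract a supporting affine function at the origin. Then $g\ge0$, and its mean
on $\partial B_5$ is at most $C\Delta g(B_6)$. Subharmonicity bounds $g$ on $B_4$, and
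convexity bounds its subgradients on $B_3$. The stationary measure $\Delta\varphi^*$ has
intensity $2$, so $\E\sup_{B_1}o\le C$.

Let $\zeta$ be a field determined by the sample and commuting with translations.
Cauchy--Schwarz gives
\begin{align*}
\PP\bigl(\zeta(Y(0))>\lambda\bigr)=\frac1\pi\,\E\,\#\{j:Y_j\in B_1,\ \zeta(Y_j)>\lambda\}
\le C\,\PP\Bigl(\sup_{B_1}\zeta>\lambda\Bigr)^{1/2}.
\end{align*}
Hence $o(Y(0))$ is tight. By \eqref{eq:GH}, so is $\int_{Y(0)+B_1}|\mathcal E|$.

Write $y=D_0$ for the lift of $Y(0)$, and abbreviate $\Gamma=\Gamma(0,y)$ and $o=o(y)$. Let
$p\in\partial\varphi^*(y)$ be nonzero, put $e=p/|p|$, and choose
$p'\in\partial\varphi^*(y-e)$. Since $\varphi(0)\ge-\varphi^*(y-e)$,
\begin{align*}
\Gamma\ge\varphi^*(y)-\varphi^*(y-e)\ge p'\cdot e\ge|p|-o .
\end{align*}
Thus every sample point in $y+B_2$ has $|\bar x_j|\le\Gamma+2o$, and therefore
$|Y_j-\bar x_j-D_0|\le2+\Gamma+2o$.

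For $w\in y+B_1$, put $m(w)=\sum_j\chi(Y_j-w)$, so that $m(w)\ge\chi(y-w)$. The definition
of $\mathcal E$ gives
\begin{align*}
m(w)\,|D_0-F_\chi(w)|\le|\mathcal E(w)|+m(w)(2+\Gamma+2o).
\end{align*}
Multiplying by $\chi(y-w)/m(w)\le1$ and integrating over $w$, we obtain
\begin{align*}
|D_0-\chi*F_\chi(y)|\le\int_{y+B_1}|\mathcal E|+2+\Gamma+2o .
\end{align*}
The right side is tight. Finally, the kernel $\chi*\chi*K-K_1$ is odd and bounded, and by the
mean value property it vanishes outside $B_2$. So $\chi*F_\chi(y)-F_1(y)=\OO(1)$ by
\eqref{eq:rosenthal}.
\end{proof}

\end{document}
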